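# Pinsker's theorem beyond Hilbert space: exact risk, bit cost and metric entropy of Sobolev balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor 1 + o(1), the minimax $L_q$ risk over the unit ball of $W^{m,p}$ in Gaussian white noise. The result holds in every dimension, with or without a limit on the number of bits in the estimate. For $q<p(1+2m/d)$ the risk is a maximal Shannon distortion–rate function. For $q>p(1+2m/d)$ it is the maximum of an entropy term and a term given by the sharp Gagliardo–Nirenberg constant. Deterministic codes attain both bounds. The noiseless case shows that the normalized entropy numbers of $W^{m,p}(\mathbb T^d)\hookrightarrow L_q$ converge whenever $m/d>1/p-1/q$.

## 1. Problem and results

Fix integers $d,m\ge1$ and exponents $1\le p\le\infty$, $1\le q<\infty$ with $m/d>1/p-1/q$. Fix any norm on the tensor $\nabla^m f$ of $m$-th derivatives. Let
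$$\mathcal F=\Big\{f\in W^{m,p}(\mathbb T^d):\ \|\nabla^m f\|_p\le1,\ \Big|\int f\Big|\le 1\Big\}.$$
We observe $Y=f+\varepsilon\dot W$, where $\dot W$ is white noise. Define
$$R(\varepsilon,B)=\inf_{\hat f}\sup_{f\in\mathcal F}\mathbb E\|\hat f(Y)-f\|_q^q ,$$
where $\hat f$ is deterministic and takes at most $2^B$ values.

Thus $R(\varepsilon,\infty)$ is the ordinary minimax risk. Also $R(0,B)=e_q(B)^q$, where $e_q(B)$ is the smallest radius at which $2^B$ balls of $L_q$ cover $\mathcal F$.

Put
$$q_*=p(1+2m/d).$$
Whenever noise is present we assume $q_*>2$. This is the condition that $\mathcal F$ be precompact in $L_2$.

### 1.1 Previous results

The orders of magnitude of the minimax risk [7, 14] and of the entropy [5, 17] are classical. Exact asymptotics are known in the following cases.

* **Minimax risk.** Pinsker [22] solved the case $p=q=2$. Recent extensions treat general domains, second-order terms and hypoelliptic operators [1, 4], all for Hilbert-space ellipsoids. Korostelev [18] and Donoho [11] solved the case of Hölder classes with sup-norm loss.
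* **Sequence spaces.** Donoho and Johnstone [13, 16] obtained exact asymptotics for $\ell_p$ balls and Besov bodies. Allard and Bölcskei [3] bound the leading entropy constant of $\ell_p$ ellipsoids. Passing from coefficient norms to Sobolev and $L_q$ norms loses constant factors outside the Hilbert case.
* **Entropy.** The constant is known for Lipschitz functions of one variable in the sup norm [17], and for $p=q=2$ [2, 12, 19]. For $p=q=2$, Donoho [12] identified Kolmogorov's entropy with a maximal Shannon rate–distortion function.
* **Noise and bits together.** Zhu and Lafferty [23] solved the case $p=q=2$, $d=1$, with the risk averaged over a random codebook. They asked whether a single code can work for the whole class, and what happens for non-Hilbert classes and $L_q$ losses.

To my knowledge, for general $p$ and $q$ even the existence of limiting constants has been open. This includes Lipschitz functions under integrated squared error.

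### 1.2 New results

We write $|g|_r$ for the $L_r$ norm with respect to *normalized* Lebesgue measure on the cube or torus in question. Information is measured in bits.

Let $Q_L=(0,L)^d$, and let $\pi$ be a finitely supported law on $W^{m,p}(Q_L)$. Its *energy* is $\mathcal E(\pi)=(\mathbb E|\nabla^m g|_p^p)^{1/p}$ for $g\sim\pi$, or the maximum of $|\nabla^m g|_\infty$ over its atoms if $p=\infty$. For $Y=g+\sigma\dot W$ on $Q_L$, its noisy distortion–rate function [10] is
$$D_\pi(\sigma,b)=\inf\big\{\mathbb E|\hat g-g|_q^q:\ g\to Y\to\hat g\text{ is Markov},\ I(Y;\hat g)\le bL^d\big\}.$$
For $\sigma\ge0$ and $0<b\le\infty$, define
$$D(\sigma,b)=\sup\big\{D_\pi(\sigma,b):\ L>0,\ \mathcal E(\pi)\le1,\ \text{the atoms of $\pi$ have compact support in }Q_L\big\}.$$

**Theorem 1 (regular zone).** Suppose $\max(q,2)<q_*$. Then $0<D(\sigma,b)<\infty$ for $(\sigma,b)\neq(0,\infty)$. As $\varepsilon\to0$ and $B\to\infty$, at any relative speed and with $B=\infty$ allowed,
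$$R(\varepsilon,B)\sim D(\varepsilon,B).$$
In particular:

* If $B\varepsilon^{2d/(2m+d)}\to b\in(0,\infty]$, then $\varepsilon^{-2mq/(2m+d)}R(\varepsilon,B)\to D(1,b)$.
* If $B\varepsilon^{2d/(2m+d)}\to0$, then $B^{mq/d}R(\varepsilon,B)\to D(0,1)$.

So every such class has a Pinsker constant, namely $D(1,\infty)$.

**Theorem 2 (metric entropy).** For all $1\le p,q\le\infty$ with $m/d>1/p-1/q$, the limit
$$\mathsf K_q=\lim_{B\to\infty}B^{m/d}e_q(B)$$
exists in $(0,\infty)$. For $q<\infty$ it equals $D(0,1)^{1/q}$. Moreover $\mathsf K_\infty=\lim_{q\to\infty}\mathsf K_q$.

For the remaining range put
$$\gamma=m+\frac d2-\frac dp,\qquad \theta=\frac{d(1/2-1/q)}{\gamma},\qquad 
\mathsf G=\sup_{0\ne U\in C_c^\infty(\mathbb R^d)}\frac{\|U\|_q}{\|\nabla^mU\|_p^{\theta}\,\|U\|_2^{1-\theta}} .$$
If $2<q_*<q$, then $\gamma>0$, $0<\theta<1$ and $\theta q>p$. The Gagliardo–Nirenberg inequality [21] says that $\mathsf G<\infty$.

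**Theorem 3 (sparse zone).** Suppose $2<q_*<q<\infty$. As $\varepsilon\to0$ and $B\to\infty$, with $B=\infty$ allowed,
$$R(\varepsilon,B)^{1/q}\sim\max\Big\{\mathsf G\Big(\frac{2d}{\gamma}\,\varepsilon^2\ln\frac1\varepsilon\Big)^{(1-\theta)/2},\ \mathsf K_q\,B^{-m/d}\Big\}.$$

In this zone quantization costs nothing to first order until the budget falls below a sharp threshold. This differs from the smooth tradeoff in [23].

For example, take the total variation constraint $d=m=p=1$, with $q>3$. We have $\|U\|_q^q\le(\|U'\|_1/2)^{q-2}\|U\|_2^2$, with equality in the limit for indicators of intervals. Hence $\mathsf G^q=2^{2-q}$ and
$$R(\varepsilon,\infty)\sim2^{4-q}\varepsilon^2\ln(1/\varepsilon).$$

**Consequences.** Our lower bounds allow shared randomness, and our codes are deterministic. Thus the universal codes sought in [23] exist, although ours are not drawn from the ensemble used there.

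The lower bounds use functions supported inside $(0,1)^d$ whose derivatives of order below $m$ tend to zero in $L_p$. So the theorems hold, with the same constants, for the unit ball of the full Sobolev norm and for zero boundary conditions on the cube.

**Scope.** The function $D$ is given by a variational formula, and I do not claim a closed form. The noisy problem with $q=q_*$ or $q=\infty$ is not treated, nor is fractional $m$. The codes depend on the class and are not claimed to be computationally efficient.

**Method.** We work with spatial patches instead of a basis. The main step resamples the patches of an arbitrary $f\in\mathcal F$ and glues them together with almost no gain in energy. This produces a prior, to which the definition of $D$ applies. A universal code then achieves on $f$ the distortion that is possible for this prior.

The gluing uses De Giorgi's cut-off technique from the calculus of variations. The universal code follows Robbins's compound decision idea and is related to the work of Dembo and Weissman [8]. Dereich and Scheutzow [9] used scaling and concatenation to obtain coding constants for one fixed source, fractional Brownian motion.

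## 2. Preliminaries

### Randomized encoders

Private randomness at the encoder does not change $R$. For $\varepsilon=0$, choose the nearest codeword. For $B=\infty$, apply Jensen's inequality.

In the remaining case, fix an orthonormal basis $(\varphi_j)$ and keep $Y(\varphi_1),\dots,Y(\varphi_k)$. Treat $Y(\varphi_{k+1})/\varepsilon$ as a standard normal variable. Use it to generate both the private randomness and pure noise in all coordinates $j>k$. Since $\mathcal F$ is precompact in $L_2$, the total variation error tends to zero uniformly as $k\to\infty$. A finite codebook has bounded loss on $\mathcal F$, so the risks converge too.

We therefore randomize encoders freely. In particular, $R$, $D_\pi$ and $D$ increase with the noise level and decrease with the budget.

### Scaling

Let $\lambda\pi$ be the law of $\lambda g$. Multiplication by $\lambda$ and the dilation $g\mapsto s^mg(\cdot/s)$ give
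$$D_{\lambda\pi}(\lambda\sigma,b)=\lambda^qD_\pi(\sigma,b),\qquad D(s^{m+d/2}\sigma,s^{-d}b)=s^{mq}D(\sigma,b).\tag{1}$$
By monotonicity, for $0<\lambda\le1$,
$$D_{\lambda\pi}(\sigma,b)\ge\lambda^qD_\pi(\sigma,b),\quad D(\sigma/\lambda,b)\le\lambda^{-q}D(\sigma,b),\quad D(\sigma,\lambda b)\le\lambda^{-mq/d}D(\sigma,b).\tag{2}$$

Let $\mathbb T_N$ be the torus of side $N$, and let $\mathcal F_N=\{N^mf(\cdot/N):f\in\mathcal F\}$. Its members satisfy $|\nabla^mf|_p\le1$. The minimax risk over $\mathcal F_N$ with loss $|\cdot|_q^q$, noise level $\sigma$ and $bN^d$ bits is
$$R_N(\sigma,b)=N^{mq}R(\sigma N^{-m-d/2},\,bN^d).\tag{3}$$

### Entropy bound

We use the Birman–Solomjak theorem [5, 15]. If $1\le p,r\le\infty$ and $m/d>1/p-1/r$, then the unit ball of $W^{m,p}$ on a cube or torus is covered by $2^B$ balls of radius $CB^{-m/d}$ in $L_r$.

Replacing an estimator by its nearest net point gives
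$$R(\varepsilon,B)^{1/q}\le e_q(B)+2R(\varepsilon,\infty)^{1/q}.\tag{4}$$

### Wavelets

Take a periodized orthonormal basis of compactly supported $C^m$ wavelets $\psi_{jk}$ that annihilate polynomials of degree below $m$ [20]. Level $j$ has spatial scale $2^{-j}$. Let $\beta_j=(\beta_{jk})_k$ be the coefficients of a function with $\|\nabla^mf\|_p\le1$. Bounded overlap and Poincaré's inequality give
$$\Big\|\sum_kc_k\psi_{jk}\Big\|_r\le C2^{jd(1/2-1/r)}\|c\|_{\ell_r},\qquad \|\beta_j\|_{\ell_p}\le C2^{-j\gamma}.\tag{5}$$
Hence, if $p\le r<\infty$ and $|c_k|\le\min(|\beta_{jk}|,\lambda)$, then
$$\Big\|\sum_kc_k\psi_{jk}\Big\|_r\le C\lambda^{1-p/r}\,2^{j(d/2)(1-q_*/r)}.\tag{6}$$
Soft thresholding at level $\lambda$ satisfies
$$|\mathrm{soft}_\lambda(\beta+z)-\beta|\le\min(|\beta|,2\lambda)+(|z|-\lambda)_+.\tag{7}$$

The following rate bound is standard [7]. We include its short proof.

**Lemma 4.** If $2\le r<q_*$, some estimator satisfies $\sup_{\mathcal F}(\mathbb E\|\hat f-f\|_r^r)^{1/r}\le C\varepsilon^{2m/(2m+d)}$ for $\varepsilon\le1$.

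*Proof.* Replace $p$ by $\min(p,r)$, which preserves $r<q_*$. Choose $J$ with $2^{-J(m+d/2)}\asymp\varepsilon$. Keep the observed mean and all observed coefficients at levels $j\le J$. By (5), their error is $O(\varepsilon2^{Jd/2})=O(2^{-Jm})$.

Threshold level $J+l$ at $l\varepsilon$. By (5)–(7), its error is at most
$$C2^{-Jm}\big(l\,2^{l(d/2)(1-q_*/r)}+2^{ld/2}e^{-l^2/(2r)}\big).$$
This is summable over $l\ge1$. ∎

### Two elementary lemmas

**Lemma 5 (cut-offs).** Let $O$ be a cube or a ball, and let $\chi\in C_c^\infty(O)$. For all $M,\eta>0$ there is $\delta>0$ such that, with all norms taken on $O$,
$$\|\nabla^mw\|_p\le M,\quad \|w\|_1\le\delta\quad\Longrightarrow\quad\|\nabla^m(\chi w)-\chi\nabla^mw\|_p\le\eta .$$

*Proof.* Such $w$ are bounded in $W^{m,p}(O)$, which embeds compactly in $W^{m-1,p}(O)$ for $1\le p\le\infty$. So they tend to zero in $W^{m-1,p}(O)$ as $\delta\to0$. Now apply Leibniz's rule. ∎

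**Lemma 6 (independent cells).** Suppose that $g=h_i+U_i$ on disjoint translates of $Q_L$, where the $h_i$ are deterministic and the $U_i$ are independent. Suppose that $g$ is deterministic elsewhere, and let $g\to Y\to\hat g$ be Markov. On cell $i$ put $Z_i=Y-h_i$ and $a_i=\hat g-h_i$. Then $U_i\to Z_i\to a_i$ is Markov, and
$$\sum_iI(Z_i;a_i)\le I(Y;\hat g).$$
If several $U_i$ have the same law, the average of their channels $Z_i\to a_i$ has their average distortion and at most their average information.

*Proof.* Given $Z_i$, the variable $U_i$ is independent of $Y$, which gives the Markov property. The $Z_i$ are independent, so the chain rule gives the inequality. Finally, distortion is linear in the channel and mutual information is convex in it. ∎

## 3. The lower bound

**Proposition 7.** $\liminf_{N\to\infty}R_N(\sigma,b)\ge D(\sigma,b)$.

*Proof.* Take $\pi$ as in the definition of $D$, and take $\lambda<1$. Place independent samples from $\lambda\pi$ in $\lfloor N/L\rfloor^d$ disjoint cells of $\mathbb T_N$, and put $g=0$ elsewhere. By the law of large numbers, $\mathbb P(g\in\mathcal F_N)\to1$.

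Given an estimator, truncate its absolute value at each $x$ at the largest possible value of $|g(x)|$. This does not increase the loss, and it bounds the loss uniformly in $N$. So the Bayes risk of the truncated estimator is at most the original maximal risk plus $o(1)$.

We have $I(Y;\hat g)\le bN^d$, even with shared randomness. For large $N$ the cells fill at least a fraction $\lambda$ of the torus. By Lemma 6 and (2), the Bayes risk is at least $\lambda^{q+1}D_\pi(\sigma,b/\lambda)$. Take the supremum over $\pi$, apply (2), and let $\lambda\to1$. ∎

Together with (4) and Lemma 4, this shows that $D$ is finite when $\sigma=0$, and for all $\sigma$ in the regular zone.

A two-point prior shows that $D(1,\infty)>0$. A uniform prior on four distinct functions on $Q_1$ shows, by Fano's inequality, that $D(0,1)>0$. Scaling and monotonicity then give $D>0$ away from $(0,\infty)$.

We will also need $D$ to bound the distortion of priors that have a periodic background.

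**Lemma 8.** Let $\pi$ be finitely supported on $W^{m,p}(\mathbb T_L)$, with all atoms agreeing near $\partial Q_L$. If $\mathcal E(\pi)\le c$, then $D_\pi(c\sigma,b)\le c^qD(\sigma,b)$.

*Proof.* By (1) we may assume $c=1$. Let $\bar g$ be the mean of $\pi$, extended periodically. By convexity, $|\nabla^m\bar g|_p\le1$.

Fix $\lambda<1$. Choose $\zeta\in C_c^\infty(Q_1)$ with $0\le\zeta\le1$ and with $\zeta=1$ on a cube of volume greater than $\lambda$. On $Q_{kL}$, start from the function $\zeta(x/(kL))\bar g(x)$. On every $L$-cell where the cut-off equals one, replace $\bar g$ by an independent sample from $\pi$.

The resulting prior $\pi'$ has compactly supported atoms and energy at most $1+O(1/k)$. For large $k$ we therefore have $\mathcal E(\lambda\pi')\le1$. By (2) and Lemma 6,
$$D(\sigma,\lambda b)\ge\lambda^qD_{\pi'}(\sigma,\lambda b)\ge\lambda^{q+1}D_\pi(\sigma,b).$$
Let $\lambda\to1$ and use (2). ∎

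## 4. A universal code for Gaussian observations

Fix finite sets $\mathcal T,\mathcal S,\mathcal A$, a measurable map $S:\mathbb R^k\to\mathcal S$, and $\sigma\ge0$. Fix a bounded loss $\ell:\mathbb R^k\times\mathcal A\to[0,\infty)$ that is Lipschitz in its first argument.

Given labels $t\in\mathcal T^n$ and means $\mu\in(\mathbb R^k)^n$, let
$$Z_i=\mu_i+\sigma\xi_i,\qquad X_i=(t_i,S(Z_i)),$$
where the $\xi_i$ are independent standard normal vectors. Let $\iota$ be uniform on $\{1,\dots,n\}$. Define $\Delta(t,\mu,\rho)$ as the minimum of $\mathbb E\ell(\mu_\iota,a)$ over channels $X_\iota\to a$ with $I(X_\iota;a\mid t_\iota)\le\rho$.

**Lemma 9.** Fix $\rho\ge0$ and $\eta>0$. For all large $n$ and every $t$ there are a codebook $\mathcal C_t\subset\mathcal A^n$ of size at most $2^{n(\rho+\eta)}$ and a randomized encoder $Z\mapsto a\in\mathcal C_t$ such that, **for every** $\mu$,
$$\frac1n\sum_i\mathbb E\ell(\mu_i,a_i)\le\Delta(t,\mu,\rho)+\eta .$$

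*Proof.* **Codebook.** We use the standard counting bounds for types [6]. Write $\hat{\mathsf H}$ for empirical conditional entropy. Include each word $a\in\mathcal A^n$ independently with probability
$$\min\{1,\ 2^{n(\rho+2\eta/3-\hat{\mathsf H}(a|t))}\}.$$
The expected size is at most $n^{O(1)}2^{n(\rho+2\eta/3)}$. So the size bound holds with probability tending to one.

Let $x$ be a sequence with labels $t$. A *shell* of $x$ is the set of words having a prescribed joint type with $x$. If $V$ is the corresponding conditional type, then the $i$-th letter of a uniform word in the shell has law $V(\cdot|x_i)$. Call the shell *feasible* if
$$\hat{\mathsf H}(a|t)-\hat{\mathsf H}(a|x)\le\rho+\eta/3 .$$

A shell has at least $n^{-O(1)}2^{n\hat{\mathsf H}(a|x)}$ elements. Hence a feasible shell either lies entirely in the codebook, or contains at least $n^{-O(1)}2^{n\eta/3}$ codewords in expectation.

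Apply Chernoff's bound, with a union bound over the exponentially many sequences, shells, positions and letters. We can then fix a codebook of the required size such that every feasible shell contains codewords, and the $i$-th letter of a uniform one has law $V(\cdot|x_i)+o(1)$. The $o(1)$ is uniform.

**Estimating the loss.** Put $h_{s,a}(\mu)=\mathbb P(S(\mu+\sigma\xi)=s)\,\ell(\mu,a)$. For every $\delta>0$ there is a bounded function $\tilde h_{s,a}$ with
$$\sup_{\mu\in\mathbb R^k}|\mathbb E\tilde h_{s,a}(\mu+\sigma\xi)-h_{s,a}(\mu)|\le\delta .$$
If $\sigma=0$, take $\tilde h=h$. If $\sigma>0$, then $h$ is bounded and Lipschitz. Choose an approximate identity $\kappa$ with $\hat\kappa\in C_c^\infty$ and $\|h*\kappa-h\|_\infty\le\delta$. Take $\tilde h=h*\tilde\kappa$, where $\tilde\kappa$ is the Schwartz function with Fourier transform $\hat\kappa(\omega)e^{\sigma^2|\omega|^2/2}$.

For a letter $x=(t',s)$, consider the three arrays
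$$\Gamma(x,a)=\frac1n\sum_{i:\,t_i=t'}h_{s,a}(\mu_i),\qquad
\Gamma'(x,a)=\frac1n\sum_{i:\,X_i=x}\ell(\mu_i,a),\qquad
\tilde\Gamma(x,a)=\frac1n\sum_{i:\,t_i=t'}\tilde h_{s,a}(Z_i).$$
By Chebyshev's inequality, the following event has probability $1-o(1)$ uniformly in $t$ and $\mu$: the three arrays agree entrywise within $2\delta$, and the empirical law of the $X_i$ is within $o(1)$ of the law of $X_\iota$.

**Encoder.** Choose a feasible shell of $X$ that minimizes $\sum V(a|x)\tilde\Gamma(x,a)$, where the sum is over $a$ and the letters $x$ that occur. Feasible shells exist, since a constant word forms one. Send a uniform codeword from the chosen shell. Given $Z$, the expected loss is $\sum V\Gamma'+o(1)$.

Let $V^*$ attain $\Delta$, so that $\Delta=\sum V^*\Gamma$. Rounding $V^*$ to a conditional type changes the joint empirical law and $\sum V^*\Gamma'$ by $O(1/n)$. On the event above, the rounded channel is feasible, by uniform continuity of mutual information.

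On that event the chosen shell therefore has loss at most $\Delta+6\delta|\mathcal T||\mathcal S|+o(1)$. Since $\ell$ is bounded, taking $\delta$ small completes the proof. ∎

## 5. The upper bound in the regular and noiseless cases

**Proposition 10.** Assume either that $\sigma=0$ and $b<\infty$, or that $\sigma>0$ and $\max(q,2)<q_*$. For every $\eta\in(0,1)$ there is a *finite* $b'\le(1+\eta)b+2\eta$ with
$$\limsup_{N\to\infty}R_N(\sigma,b')^{1/q}\le D(\sigma,b)^{1/q}+O(\eta).$$
The implied constant does not depend on $\eta$.

*Proof.* Choose a finite $r>q$ with $m/d>1/p-1/r$. If $\sigma>0$, also require $2\le r<q_*$. All parameters below are fixed before $N\to\infty$, and none depends on $f$.

**Step 1: a cheap pilot.** With independent white noise $\dot W'$, form
$$Y^{(1)}=Y+\sigma\eta^{-1}\dot W',\qquad Y^{(2)}=Y-\sigma\eta\dot W' .$$
These are independent observations of $f$. The second has noise level $\sigma_2=\sigma\sqrt{1+\eta^2}\le(1+\eta)\sigma$.

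By Lemma 4 (needed only if $\sigma>0$), the entropy bound, and (4) in $L_r$, there is an estimator $f^0(Y^{(1)})$ that uses $\eta N^d$ bits and satisfies
$$\sup_{f\in\mathcal F_N}\mathbb E|f^0-f|_r^r\le C_1^r .$$
Here $C_1$ depends on $\eta$ but not on $N$. Put $C_2=2C_1+3$, and make the following choices in order.

1. Choose $H\ge1$ with $H^{q-r}C_2^r\le\eta^q$. Write $[v]$ for the pointwise truncation of $v$ to $[-H,H]$.
2. Choose $\tau\in(0,\eta)$ with $2H\tau^{1/q}\le\eta$.
3. Choose $M\ge1$ with $(1+C_1^r)M^{-r}\le\tau^3$.
4. Choose $\chi_0\in C_c^\infty(Q_1)$ with $0\le\chi_0\le1$ and $\chi_0=1$ outside a set of measure $\tau$.
5. Choose $L\ge1$ so large that $\chi=\chi_0(\cdot/L)$ satisfies, for all $w$ on $Q_L$,
$$|\nabla^mw|_p\le2M^r,\quad |w|_1\le4M+2\quad\Longrightarrow\quad|\nabla^m(\chi w)-\chi\nabla^mw|_p\le\eta .\tag{8}$$

The last choice is possible by Lemma 5 applied to $L^{-m}w(L\,\cdot)$.

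By (3), $R_N\le(N/N')^{mq}R_{N'}$ for $N'\le N$. So we may assume that $N/L$ is an integer. Divide $\mathbb T_N$ into $n=(N/L)^d$ cells. A subscript $i$ denotes restriction to cell $i$, translated to $Q_L$.

**Step 2: labels known to the decoder.** Let $\mathcal P$ be the space of polynomials of degree below $m$, and let
$$\mathcal U=\{u\in W^{m,p}(Q_L):|\nabla^mu|_p\le M^r\}.$$
By Poincaré's inequality and compactness, there is a finite set $\mathcal T_0\subset\mathcal U$ such that every member of $\mathcal U$ lies within $|\cdot|_r$-distance 1 of $\mathcal T_0+\mathcal P$.

If $f^0_i$ lies within distance $M+1$ of $\mathcal T_0+\mathcal P$, let $f^1_i=t_i+P_i$ be a nearest point, with $t_i\in\mathcal T_0$ and $P_i\in\mathcal P$. Otherwise put $f^1_i=f^0_i$ and give the cell an extra label $t_i=*$. Both $f^1$ and the labels are functions of the pilot.

Put $v=f-f^1$ and $s_i=|f_i-f_i^0|_r$. If $f_i\in\mathcal U$, then $|v_i|_r\le2s_i+1$. Otherwise $|v_i|_r\le s_i+2M$. By Markov's inequality, cells of the second kind form a fraction at most $M^{-r}$. Hence
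$$\mathbb E|v|_r^r\le C_2^r,\qquad\text{and so}\qquad\mathbb E|v-[v]|_q^q\le\eta^q.\tag{9}$$

Call cell $i$ *good* if $f_i\in\mathcal U$ and $s_i\le M$. The fraction $\alpha$ of bad cells satisfies $\mathbb E\alpha\le\tau^3$. A good cell has $t_i\ne*$, and its residual $v_i$ belongs to
$$\mathcal V=\{u:\ |\nabla^mu|_p\le2M^r,\ |u|_r\le2M+1\}.$$
This set is precompact in $L_r(Q_L)$.

If two good cells $i,j$ have the same label, then $f_i^1-f_j^1\in\mathcal P$. Therefore
$$\nabla^m(v_j-v_i)=\nabla^mf_j-\nabla^mf_i,\tag{10}$$
and (8) applies to $w=v_j-v_i$.

In Steps 3–5 we fix $f$ and condition on $Y^{(1)}$. These steps only prove that a good channel exists. The encoder will not need to know it.

**Step 3: resampling the patches.** Independently for each good cell $i$, choose $j(i)$ uniformly among the good cells with label $t_i$. Define a random function $g\in W^{m,p}(\mathbb T_N)$ by
$$g_i=f_i+\chi\,(v_{j(i)}-v_i)\quad\text{on good cells},\qquad g_i=f_i\quad\text{on bad cells}.$$
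By (8) and (10), on a good cell $\nabla^mg_i$ is within $\eta$, in the norm $|\cdot|_p$, of
$$(1-\chi)\nabla^mf_i+\chi\nabla^mf_{j(i)} .$$

If $p=\infty$, this expression has norm at most 1. If $p<\infty$, its $p$-th power is pointwise at most
$$(1-\chi)|\nabla^mf_i|^p+\chi|\nabla^mf_{j(i)}|^p.$$
Each good cell is selected once in expectation. So integrating, summing over the good cells and taking expectations returns exactly $\int|\nabla^m f|^p$ over those cells.

In both cases the law of $g$ has energy at most $1+\eta$. Its atoms agree near $\partial Q_N$. By Lemma 8, at noise level $\sigma_2$ it admits a channel with information at most $bN^d$ and distortion at most $(D^{1/q}+O(\eta))^q$, where $D=D(\sigma,b)$.

Let $n_t$ be the number of good cells with label $t$. For $n_t>0$, let $u^t$ be uniform among their residuals. Lemma 6 gives channels $\chi u^t+\sigma_2\dot W\to\tilde a^t$, with mutual informations $I_t$, such that
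$$\sum_t\frac{n_t}nI_t\le bL^d,\qquad\Big(\sum_t\frac{n_t}n\mathbb E|\tilde a^t-\chi u^t|_q^q\Big)^{1/q}\le D^{1/q}+O(\eta).\tag{11}$$
The input of such a channel can be simulated from $Z=u^t+\sigma_2\dot W$, as $\chi Z+\sigma_2\sqrt{1-\chi^2}\,\dot W''$ with fresh noise $\dot W''$. By data processing, we may regard these as channels with input $Z$, and (11) still holds.

**Step 4: finite alphabets.** Let $\Pi$ denote averaging over a grid of $k$ equal subcubes of $Q_L$. Identify its range with $\mathbb R^k$ using an $L_2$-orthonormal basis. By compactness, we can choose the grid so that $|u-\Pi u|_q\le\tau$ for all $u\in\mathcal V$. If $\sigma>0$, we also require $\|u-\Pi u\|_2\le\tau\sigma_2$.

Let $\mathcal A$ be the set of grid step functions with values in a fixed finite $\tau$-net of $[-H,H]$. Define
$$\ell(\mu,a)=|[\mu]-a|_q^q\le(2H)^q.$$
Replace the output $\tilde a^t$ by a rounding $a\in\mathcal A$ of $\Pi[\tilde a^t]$. Averaging and truncation are contractions, and $[u]=[\chi u]$ wherever $\chi=1$. Hence
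$$|[\Pi u]-a|_q\le|\Pi u-u|_q+2H\tau^{1/q}+|\chi u-\tilde a^t|_q+\tau .$$
So (11) holds with the loss $\ell(\Pi u^t,a)$.

Next let $S$ be a finite partition of $\mathbb R^k$, consisting of small cubes that fill a large box, together with the complement of the box. We write $S$ also for $S(\Pi Z)$. Replace each channel by the following one: given $(t,S)$, draw $Z'$ from the conditional law of $Z$ given $(t,S)$, and apply the old channel to $Z'$.

The law of $(t,S,a)$ is unchanged, so the information does not increase. The partition can be chosen, depending only on $\mathcal V$ and the fixed parameters, so that the distortion bound also survives:

* Suppose $\sigma=0$. Make the parts that meet $\Pi\mathcal V$ have $|\cdot|_q$-diameter at most $\tau$. Then $|\Pi Z-\Pi Z'|_q\le\tau$. So the $q$-th root of the distortion grows by at most $\tau$.
* Suppose $\sigma>0$. For $u\in\mathcal V$, the component $(1-\Pi)Z$ is independent of $\Pi Z$ and within $\tau/2$ of pure noise in total variation. Choose the partition so that replacing $\Pi Z$ by a uniform point of its cube (or a fixed point, outside the box) changes its law by at most $\tau/2$, for all $u\in\mathcal V$. Then a single kernel reconstructs $(S,Z)$ from $S$ to within $\tau$, for every $u\in\mathcal V$. Averaging over $u^t$ shows that this kernel is, on average over $S$, within $\tau$ of the conditional law of $Z$. So the laws of $(u^t,Z)$ and $(u^t,Z')$ are within $2\tau$. The distortion grows by at most $2\tau(2H)^q\le2\eta^q$.

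We now have channels $V(a\mid t,s)$ between fixed finite alphabets that satisfy (11) with loss $\ell$.

**Step 5: the bad cells.** Put $\rho=bL^d$ if $b<\infty$, and $\rho=\log_2|\mathcal A|$ if $b=\infty$. In both cases the average information in (11) is at most $\rho$.

The vectors $\Pi(Y^{(2)}_i-f_i^1)$ are independent Gaussians with means $\mu_i=\Pi v_i$ and noise level $\sigma_2$. Define $X_i$ and $\Delta$ from them as in Section 4, with label set $\mathcal T_0\cup\{*\}$. Let
$$\nu(t,s)=\frac1n\sum_{i\text{ good}}\mathbb P(X_i=(t,s)).$$
Let $\bar V_t$ be the output law on the good cells with label $t$, chosen arbitrarily if there are none. Put $c(t,s)=\mathrm{KL}(V(\cdot|t,s)\,\|\,\bar V_t)$. Then $\sum\nu c\le\rho$.

Replace $V(\cdot|t,s)$ by $\bar V_t$ whenever $\nu(t,s)=0$ or $c(t,s)>\rho/\tau$. This affects $\nu$-mass at most $\tau$. With $\bar V_t$ held fixed, the new channel has $c\le\rho/\tau$ everywhere. If $\alpha\le\tau^2$, then over *all* cells
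$$I(X_\iota;a\mid t_\iota)\le\mathbb E\,c(X_\iota)\le\rho+\alpha\rho/\tau\le(1+\tau)\rho .$$
The modification and the bad cells add at most $(\tau+\alpha)(2H)^q$ to the distortion. Thus
$$\Delta(t,\mu,(1+\tau)\rho)^{1/q}\le D^{1/q}+O(\eta)\qquad\text{whenever }\alpha\le\tau^2 .\tag{12}$$

**Step 6: the code.** Send the pilot. Then send the word $(a_i)$ given by Lemma 9, with rate $(1+\tau)\rho$ and tolerance $\eta^q$. The decoder outputs $f_i^1+a_i$ on cell $i$. The rate per unit volume is finite and at most $(1+\eta)b+2\eta$.

The error on cell $i$ is
$$(v_i-[v_i])+([v_i]-[\mu_i])+([\mu_i]-a_i).$$
We bound each term in the norm $(\mathbb E|\cdot|_q^q)^{1/q}$ on $\mathbb T_N$.

* The first term is at most $\eta$, by (9).
* The second term is at most $\tau$ on good cells and $2H$ on bad cells. So it is $O(\eta)$.
* The third term is at most $D^{1/q}+O(\eta)$, by Lemma 9, (12), and $\mathbb P(\alpha>\tau^2)\le\tau$.

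All three bounds are uniform over $f\in\mathcal F_N$. ∎

### Proof of Theorem 1, and of Theorem 2 for $q<\infty$

Propositions 7 and 10, with the continuity in $b$ given by (2), show that $R_N(\sigma,b)\to D(\sigma,b)$. Taking $(\sigma,b)=(0,1)$ in (3) proves Theorem 2 for $q<\infty$.

Now assume $\max(q,2)<q_*$. The function $D$ is continuous in each variable separately:

* At $\sigma>0$ and at $b<\infty$, this follows from (2).
* At $b=\infty$, it follows because $b'$ in Proposition 10 is finite. For $\sigma=0$ it follows from (1).
* At $\sigma=0$, it follows from (4) and Lemma 4, which give $D(\sigma,b)^{1/q}\le D(0,b)^{1/q}+C\sigma^{2m/(2m+d)}$.

Since $D$ is monotone in each variable, it is jointly continuous on the compact set $[0,1]\times[1,\infty]$. The $R_N$ are also monotone, so their pointwise convergence to $D$ is uniform there.

Given $(\varepsilon,B)$, take $N=\min(\varepsilon^{-2/(2m+d)},B^{1/d})$, which tends to infinity. The point $(\sigma,b)=(\varepsilon N^{m+d/2},BN^{-d})$ lies in that compact set and has $\sigma=1$ or $b=1$. So $D(\sigma,b)\ge\min\{D(1,\infty),D(0,1)\}>0$. By (1) and (3),
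$$\frac{R(\varepsilon,B)}{D(\varepsilon,B)}=\frac{R_N(\sigma,b)}{D(\sigma,b)}\to1 .$$
The two special cases follow from (1) and continuity. ∎

## 6. Entropy in the sup norm

We finish the proof of Theorem 2. Let $m>d/p$. The numbers $\mathsf K_q$ increase with $q$, and the Birman–Solomjak theorem bounds them. Let $\mathsf K$ be their limit. Clearly $\liminf B^{m/d}e_\infty(B)\ge\mathsf K$.

For the upper bound, fix $\eta\in(0,1)$ and work on $\mathbb T_N$ with $N$ an integer. The class $\mathcal F_N$ has an $L_\infty$ net with $\eta N^d$ bits, centres in $\mathcal F_N$, and radius $H=H(\eta)$. For each $q<\infty$ and large $N$, it also has a $|\cdot|_q$ net with $N^d$ bits and radius $\mathsf K+\eta$.

Given $f$, send its centres $f^0$ and $c$ in these two nets. Put $v=f-f^0$, and let $e_i$ be the $L_p$ norm of $\nabla^mv$ on the $i$-th unit cube. The $e_i$ have normalized $\ell_p$ norm at most 2.

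Fix a large $M$. All but a fraction $2/M$ of the cubes have $e_i\le M$. On these cubes, $v$ lies in a fixed precompact set of continuous functions. So for some $k=k(\eta,M)$, averaging $\Pi$ over $k$ subcubes of each unit cube gives $|v-\Pi v|\le\eta$ pointwise on them.

The decoder knows $a=\Pi(c-f^0)$, and $|a-\Pi v|_q\le\mathsf K+\eta$. The fraction of unit cubes on which $\sup|a-\Pi v|>\mathsf K+2\eta$ is therefore at most
$$k\Big(\frac{\mathsf K+\eta}{\mathsf K+2\eta}\Big)^q.$$
Choose $q$ to make this at most $1/M$. Then $f^0+a$ approximates $f$ uniformly within $\mathsf K+3\eta$, except on a fraction $3/M$ of the cubes.

Send the positions of the exceptional cubes, and describe $v$ on each to uniform accuracy $\eta$. By the Birman–Solomjak theorem, cube $i$ costs at most $C_\eta(1+e_i)^{d/m}$ bits, including a prefix code for $\lceil e_i\rceil$.

Since $d/m<p$, Hölder's inequality bounds the total extra cost by
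$$\big(C_\eta' M^{-(1-d/(mp))}+h(3/M)+o(1)\big)N^d,$$
where $h$ is the binary entropy. This is below $\eta N^d$ for large $M$. Hence
$$\limsup B^{m/d}e_\infty(B)\le(1+2\eta)^{m/d}(\mathsf K+3\eta).$$
Let $\eta\to0$. ∎

## 7. The sparse zone: proof of Theorem 3

Here $p<\infty$, and we use a different scaling with *unnormalized* norms. Put
$$\delta=\varepsilon\sqrt{(2d/\gamma)\ln(1/\varepsilon)},\qquad N=\lceil\delta^{-1/\gamma}\rceil,\qquad u=N^{m-d/p}f(\cdot/N).$$
Then $\|\nabla^mu\|_p\le1$ on $\mathbb T_N$. The noise level $\sigma=\varepsilon N^\gamma$ satisfies
$$\sigma^{-2}\sim2d\ln N.\tag{13}$$
All $L_q$ distances are multiplied by $N^{m-d/p+d/q}\sim\delta^{-(1-\theta)}$. Put
$$A=N^{m-d/p+d/q}\,\mathsf K_qB^{-m/d}.$$
We must show that the $q$-th root of the rescaled risk is asymptotic to $\max(\mathsf G,A)$.

### 7.1 Lower bound

Theorem 2 gives the lower bound $(1-o(1))A$.

For the other bound, fix $\lambda<1$. By dilation and multiplication, there is $U\in C_c^\infty$ with $\|\nabla^mU\|_p=\|U\|_2=\lambda$ and $\|U\|_q\ge\lambda^2\mathsf G$. The torus contains $\asymp N^d$ translates $U_i$ with disjoint supports.

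Consider estimators $\hat u$ whose maximal risk stays bounded, and fix $\tau>0$. Let $E_i$ be the event $\|\hat u\|_{L_q(\operatorname{supp}U_i)}>\tau$. The risk at $u=0$ bounds $\tau^q\sum_i\mathbb P_0(E_i)$. So some $i$ has $\mathbb P_0(E_i)=O(N^{-d})$.

By the Neyman–Pearson lemma and (13),
$$\mathbb P_{U_i}(E_i)\le\Phi\big(\lambda/\sigma-(1-o(1))\sqrt{2d\ln N}\big)\to0 ,$$
where $\Phi$ is the normal distribution function. The risk at $U_i$ is therefore at least $(1-o(1))(\lambda^2\mathsf G-\tau)^q$. Let $\tau\to0$ and $\lambda\to1$.

### 7.2 The undetectable part of a function

Dilate the wavelet basis to $\mathbb T_N$, and reindex it so that level $j$ has scale comparable to $2^{-j}$. Estimates (5) and (6) still hold.

For a large integer $J$, write $u=u^-+u^0+u^+$. The coarse part $u^-$ consists of the mean and the levels $j<-J$. The middle part $u^0$ consists of the levels $|j|\le J$. The fine part $u^+$ consists of the rest. By (5) and $\|\nabla^m\psi_{jk}\|_\infty\le C2^{j(m+d/2)}$,
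$$\|u^+\|_q\le C2^{-J(m-d/p+d/q)},\qquad\|\nabla^mu^-\|_\infty\le C2^{-Jd/p}.\tag{14}$$
The first bound also holds for any sub-sum of the series for $u^+$.

For a unit cube $z$, let its *window* $\Lambda(z)$ be the set of middle wavelets whose supports meet the ball of radius $J$ about its centre. Fix $\eta\in(0,1/4)$. Let $\Omega$ be the union of the cubes with $\|\beta\|_{\ell_2(\Lambda(z))}\le1+2\eta$.

**Lemma 11.** There is $s=s(\eta)$ such that the following holds for all large $J$, and then for all large $N$. For each $u$ there are a union $E$ of at most $s$ unit cubes, a function $u'$ equal to $u$ outside $E$, and a number $a\ge0$ such that, with $a'=\|\nabla^mu'\|_p$,
$$a^p+a'^p\le1+O(\eta),\qquad\|u^0\|_{L_q(\Omega)}\le\mathsf Ga^\theta+O(\eta),\qquad\|u^0\|_{L_q(\Omega\setminus E)}\le\eta .$$
Moreover $\|u-u'\|_q=O(1)$.

*Proof.* On $\Omega$, the function $u^0$ equals the sum of its terms with $|\beta|\le2$. Since $q>q_*$, (6) and (14) show that the levels $|j|>J_0$ contribute at most $\eta/2$ to this sum in $L_q$, for some $J_0=J_0(\eta)$. By (6), the terms with $|j|\le J_0$ and $|\beta|\le\tau$ also contribute at most $\eta/2$, for some $\tau=\tau(\eta)>0$.

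By (5), the remaining terms are supported on at most $s_0$ unit cubes, where $s_0$ depends on $\eta$ but not on $J$. Let $E_0$ be the union of those that lie in $\Omega$. Then $\|u^0\|_{L_q(\Omega\setminus E_0)}\le\eta$.

Fix a large $\varrho_0$. Cover $E_0$ by balls of radius $\varrho=\varrho_0$ about the centres of its cubes. Whenever two of the doubled balls meet, delete one centre and multiply $\varrho$ by 5. This ends with a cover by at most $s_0$ balls, of radius $\varrho\le5^{s_0}\varrho_0$, whose doubles $O_l$ are disjoint.

Let $\chi_l$ be a translated and dilated copy of a fixed cut-off with values in $[0,1]$, equal to 1 on the $l$-th ball and supported in $O_l$. Put $w=u-u^-$.

For large $J$, every middle wavelet that meets $O_l$ belongs to the window of its central cube, and that cube lies in $\Omega$. Hence $\|u^0\|_{L_2(O_l)}\le1+2\eta$. Using (14) and $q>2$, we get for large $J$
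$$\|w\|_{L_2(O_l)}\le1+3\eta,\qquad\|\nabla^mu^-\|_{L_p(O_l)}\le\eta/s_0 .$$

Rescale $O_l$ to a fixed ball, preserving $\|\nabla^mw\|_p\le2$. The $L_2$ norm of $w$ becomes at most $2\varrho^{-\gamma}$. By Lemma 5, if $\varrho_0$ is large enough in terms of $\eta$ alone, then
$$\|\nabla^m(\chi_lw)-\chi_l\nabla^mu\|_p\le2\eta/s_0 .$$

Put $\chi=\sum_l\chi_l$, $u'=u-\chi w$ and $a=\|\nabla^m(\chi w)\|_p$. Then
$$a\le\|\chi\nabla^mu\|_p+2\eta,\qquad a'\le\|(1-\chi)\nabla^mu\|_p+2\eta .$$
Since $\chi^p+(1-\chi)^p\le1$, we obtain $a^p+a'^p\le1+O(\eta)$.

Apply the Gagliardo–Nirenberg inequality to each $\chi_lw$. The supports are disjoint and $\theta q>p$, so
$$\|\chi w\|_q^q\le\mathsf G^q(1+3\eta)^q\sum_l\|\nabla^m(\chi_lw)\|_p^{\theta q}\le\mathsf G^q(1+3\eta)^qa^{\theta q}.$$
On $E_0$ we have $u^0=\chi w-u^+$. With (14), this gives the bound on $\|u^0\|_{L_q(\Omega)}$. Finally, let $E$ be the union of the cubes that meet some $O_l$. ∎

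### 7.3 The estimator

Let $y$ be the observed wavelet coefficients. Truncate them to $[-CN^\gamma,CN^\gamma]$, which contains the true coefficients. This can only reduce their errors. Call a cube $z$ *detected* if $\|y\|_{\ell_2(\Lambda(z))}>1+\eta$.

Define $\hat u$ as the sum of three terms:

* the observed mean;
* the coarse levels, soft-thresholded at 2;
* the function $\sum_{|j|\le J}\sum_k y_{jk}\psi_{jk}$, multiplied by the indicator of the detected cubes.

Let $\Omega'$ be the undetected part of $\Omega$, and put $X=\|\hat u-u+1_{\Omega'}u^0\|_q$. We claim that for large fixed $J$,
$$\limsup_{N\to\infty}\ \sup_u\ (\mathbb EX^q)^{1/q}\le\eta .\tag{15}$$

The fine levels are controlled by (14). The mean contributes $O(\sigma)$. On the coarse levels, the first term of (7) contributes $O(2^{-J(d/2)(1-q_*/q)})$, by (6). The second contributes $o(1)$, since $N^de^{-2/\sigma^2}\to0$.

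For the middle levels, call a cube *active* if $\|\beta\|_{\ell_2(\Lambda(z))}\ge\eta/2$. Windows have bounded size and bounded overlap. So (5) bounds the number of active cubes independently of $N$ and $u$. Let $\nu_z$ be the $\ell_2$ norm of the noise in $\Lambda(z)$.

A detected cube contributes at most $C_J\nu_z^q$ to the $q$-th power of the middle-level error. It is either active or has $\nu_z>1+\eta/2$. The active cubes contribute $O(\sigma^q)$ in expectation. By the chi-square tail bound and (13), the others contribute at most
$$N^{d-d(1+\eta/2)^2+o(1)}=o(1).$$

An undetected cube outside $\Omega$ is active and has $\nu_z>\eta$. The probability that such a cube exists tends to zero, and $\|u^0\|_q\le C_J$. This proves (15).

### 7.4 Coding the estimator

If $A<\mathsf G$, reduce $B$ until $A=\mathsf G$. If $A\to\infty$, the result follows from (4), Theorem 2 and the case $A=\mathsf G$. By passing to subsequences, it therefore suffices to treat $\mathsf G\le A=O(1)$. Then $B$ grows as a positive power of $N$.

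Take a near-optimal net of the rescaled class with $(1-\eta)B$ bits. Enlarge it to a set $\mathcal N$ by allowing boundedly many multipliers $\eta,2\eta,\dots$ and additive constants from a fine grid of size polynomial in $N$. This costs $O(\log N)$ extra bits. By Theorem 2, every $u'$ from Lemma 11 is within $Aa'+O(\eta)$ of $\mathcal N$ in $L_q$.

The encoder chooses $c\in\mathcal N$ and a union $E'$ of at most $s$ cubes so as to minimize the $L_q$ norm of $\hat u-c$ outside $E'$. By Lemma 11, the minimum $T$ satisfies
$$T\le Aa'+O(\eta)+X .$$
It then adds to $E'$ the $\lceil s/\eta^q\rceil$ remaining cubes on which this error is largest. Every cube still outside $E'$ now carries at most $\eta^qT^q/s$ of the $q$-th power of the error.

The encoder sends $c$, the set $E'$, and a description of $\hat u$ on $E'$ to $L_q$ accuracy $\eta$. Only $O(\log N)$ of the wavelets used by $\hat u$ meet any one cube, and their coefficients are polynomially bounded. So the last two items cost $O(\log^2N)=o(B)$ bits, and the budget is met.

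Let $\bar u$ be the decoded function, equal to $c$ outside $E'$. Since $E$ has at most $s$ cubes,
$$\|\bar u-\hat u\|_{L_q(E)}\le\eta T+\eta,\qquad\|\bar u-\hat u\|_q\le T+\eta .$$
Together with Lemma 11 and the definition of $X$, this gives
$$\|\bar u-u\|_{L_q(E)}\le\mathsf Ga^\theta+O(\eta+X),\qquad\|\bar u-u\|_{L_q(E^c)}\le Aa'+O(\eta+X).$$
We have $\mathsf G\le A$, $\theta q>p$, $q>p$ and $a^p+a'^p\le1+O(\eta)$. Therefore
$$\|\bar u-u\|_q\le A\,(a^{\theta q}+a'^q)^{1/q}+O(\eta+X)\le A+O(\eta+X).$$
Apply (15) and let $\eta\to0$. This proves Theorem 3. ∎
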